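\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\gh}{\mathfrak g}

\begin{document}

\title{Zero-Field Bounds for Ising Glauber Dynamics\\ in Arbitrary External Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how much an external field or a boundary condition can slow down the Glauber dynamics of a ferromagnetic Ising model on an arbitrary graph with $n$ vertices. In any field, the relaxation time is at most $4n$ times the zero-field relaxation time at half the temperature, and ``half'' cannot be replaced by a larger fraction. For fields of one sign, such as the plus boundary condition, a polynomial comparison holds at the same temperature. Both bounds extend to mixing times at the cost of a logarithm.
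\end{abstract}

\section{Introduction}

Consider the Ising measure on $\Omega=\{-1,+1\}^V$,
\begin{equation}\label{ising}
\pi_{J,h}(\sigma)\propto\exp\Big(\sum_{\{u,v\}}J_{uv}\sigma_u\sigma_v+\sum_v h_v\sigma_v\Big).
\end{equation}
Here $V$ is a set of $n$ vertices, the couplings $J_{uv}\ge0$ include the inverse temperature, and $h\in\mathbb R^V$ is an external field. In the {\em Glauber dynamics}, each spin is resampled at rate one from its conditional law given the others. We write $\trel(J,h)$ for the inverse spectral gap and $\tmix(J,h;\varepsilon)$ for the worst-case time to come within $\varepsilon$ of equilibrium in total variation. A boundary condition acts on the neighboring spins as a field. Thus $h=0$ is the free boundary condition, and the plus boundary condition is a case of $h\ge0$.

In equilibrium, zero field is the extreme case. Covariances of spins are largest at $h=0$. For $h\ge0$ this follows from the GHS inequality~\cite{GHS}, and for general $h$ it is a theorem of Ding, Song and Sun~\cite{DSS}, recently extended in~\cite{ABBD,Ho}. The dynamical counterparts are the following questions:
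\begin{itemize}
\item[(Q1)] Does rapid mixing in zero field imply rapid mixing in every field of one sign?
\item[(Q2)] Does a zero-field dynamics control the dynamics in fields of both signs?
\end{itemize}

On particular graphs, (Q1) has a long history. At low temperature, the plus boundary condition is much faster than the free one on boxes of $\mathbb Z^2$ \cite{Martinelli,LMST,GG} and on regular trees~\cite{MSW}. These results estimate the two dynamics separately, using the geometry of the graph. Fields of both signs are harder: even approximating the partition function becomes \#BIS-hard~\cite{GoJ}. Bauerschmidt and Dagallier~\cite{BD} used~\cite{DSS} to bound the log-Sobolev constant uniformly in $h$. Their bound is exponential in the zero-field susceptibility integrated over the inverse temperature, so it is suited to temperatures down to the critical one. Canonical paths give bounds that are exponential in the cut-width~\cite{BKMP}. We know of no earlier polynomial comparison with a zero-field relaxation time that holds on all graphs and at all temperatures.

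We answer both questions. Let $\Delta$ be the maximum degree of the graph of positive couplings. We prove
\begin{align}
\trel(J,h)&\le 4n\,\trel(2J,0)&&\text{for all }h,\label{intro1}\\
\trel(J,h)&\le 4(\Delta+1)n^2\,\trel(J,0)&&\text{for }h\ge0\text{ or }h\le0;\label{intro2}
\end{align}
see Theorems~\ref{thm:any} and~\ref{thm:plus}. The constants do not depend on the size of the couplings or of the field. If $2J$ is replaced by $cJ$ with $c<2$, then \eqref{intro1} fails, whatever function of $n$ is put in place of $4n$; see Theorem~\ref{thm:sharp}.

In both proofs we condition on auxiliary randomness that leaves a zero-field model on a random subset of $V$. This model must then be compared with the one on all of $V$. Peres conjectured that the zero-field relaxation time is monotone in the couplings (see~\cite{Nacu}, which treats the cycle), and this would provide the comparison. We do not prove that conjecture. We work instead with an isoperimetric constant that is within a factor $2n$ of the relaxation time, and for which the comparison can be proved.

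Section~\ref{sec:kappa} introduces this constant, and Section~\ref{sec:delete} shows that deleting vertices cannot increase it in zero field. Section~\ref{sec:any} treats arbitrary fields, and Section~\ref{sec:plus} treats fields of one sign.

When the parameters are clear we write $\pi$ for $\pi_{J,h}$ and $\pi[f]$ for expectations. For $W\subset V$, let $J|_W$ be the restriction of the couplings to $W$, and put $M_W=\sum_{v\in W}\sigma_v$ and $M=M_V$. The word ``increasing'' is meant in the weak sense, for the coordinatewise order.

\section{An isoperimetric constant for increasing sets}\label{sec:kappa}

\subsection{Notation and definition}

Let $\sigma^{w,\pm}$ be $\sigma$ with the spin at $w$ set to $\pm1$, and put
\begin{gather*}
\nabla_wf(\sigma)=f(\sigma^{w,+})-f(\sigma^{w,-}),\qquad H_w(\sigma)=h_w+\sum_{v\ne w}J_{wv}\sigma_v,\\
c_w(\sigma)=\min\{\pi(\sigma^{w,+}),\pi(\sigma^{w,-})\}.
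\end{gather*}
The symbol $\sum^+$ denotes a sum over the pairs $(w,\sigma)$ with $\sigma_w=+1$, that is, over the edges of the cube $\Omega$. Let $E_w$ be conditional expectation given all spins except $\sigma_w$. The dynamics has generator $L=\sum_w(E_w-I)$, semigroup $P_t=e^{tL}$, and Dirichlet form
\begin{equation}\label{dirichlet}
\mathcal E(f,g)=-\pi[fLg]=\sum\nolimits^+\frac{\pi(\sigma^{w,+})\pi(\sigma^{w,-})}{\pi(\sigma^{w,+})+\pi(\sigma^{w,-})}\,\nabla_wf\,\nabla_wg .
\end{equation}
The fraction lies between $c_w/2$ and $c_w$. Since $J\ge0$, the dynamics from all initial states can be coupled so as to preserve the order~\cite{LP}. In particular, $P_t$ maps increasing functions to increasing functions.

Define
\begin{equation}\label{Ddef}
D(f)=\sum\nolimits^+c_w|\nabla_wf|=\min_{(g_w)}\sum_w\pi\big[|f-g_w|\big],
\end{equation}
where each $g_w$ ranges over the functions that do not depend on $\sigma_w$. The minimum is attained by evaluating $f$ at the more likely value of $\sigma_w$:
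\begin{equation}\label{gdef}
g_w(\sigma)=\begin{cases}f(\sigma^{w,+})&\text{if }H_w(\sigma)\ge0,\\ f(\sigma^{w,-})&\text{if }H_w(\sigma)<0.\end{cases}
\end{equation}
If $f$ is increasing, then so is this $g_w$, because $H_w$ is increasing.

Our constant is
\begin{equation}\label{kappadef}
\kappa(J,h)=\max_A\frac{\Cov(1_A,M)}{D(1_A)},
\end{equation}
where $A$ ranges over the increasing sets other than $\emptyset$ and $\Omega$. It is positive, as one sees by letting $A$ consist of the all-plus state. It is continuous in $(J,h)$. Both $\Cov(f,M)$ and $D(f)$ are integrals over $s$ of their values at $1_{\{f>s\}}$, so
\begin{equation}\label{iso}
\Cov(f,M)\le\kappa\,D(f)\qquad\text{for every increasing }f.
\end{equation}

\subsection{Relaxation and mixing}

The next lemma turns \eqref{iso} into decay of the expected number of disagreements. The same device is used for random-cluster dynamics in~\cite{FGZ}.

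\begin{lemma}\label{lem:kappa}
For all $J\ge0$, $h\in\mathbb R^V$ and $\varepsilon\in(0,1)$,
\[
\trel(J,h)\le\kappa(J,h)\le2n\,\trel(J,h),\qquad \tmix(J,h;\varepsilon)\le\kappa(J,h)\log(n/\varepsilon).
\]
\end{lemma}

\begin{proof}
For any set $A$ other than $\emptyset$ and $\Omega$,
\[
\Cov(1_A,M)=\Var(1_A)\big(\pi[M\mid A]-\pi[M\mid A^c]\big)\le2n\Var(1_A).
\]
Also $\Var(1_A)\le\trel\,\mathcal E(1_A,1_A)\le\trel\,D(1_A)$. Hence $\kappa\le2n\,\trel$.

Let $\oplus$ and $\ominus$ be the all-plus and all-minus states. The function $\rho=1_{\oplus}/\pi(\oplus)-1_{\ominus}/\pi(\ominus)$ is increasing and has mean zero. By reversibility,
\[
q(t):=P_tM(\oplus)-P_tM(\ominus)=\Cov(P_t\rho,M).
\]
Since $P_t\rho$ is increasing and $\nabla_wM=2$, \eqref{dirichlet} and \eqref{iso} give
\[
q'(t)=-\mathcal E(P_t\rho,M)\le-D(P_t\rho)\le-q(t)/\kappa .
\]
Thus $q(t)\le2ne^{-t/\kappa}$. In the monotone coupling, $q(t)/2$ is the expected number of sites at which the top and bottom trajectories differ, and all other trajectories lie between these two. The worst-case distance to equilibrium is therefore at most $ne^{-t/\kappa}$. This proves the mixing bound. It also forces every nonzero eigenvalue of $-L$ to be at least $1/\kappa$.
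\end{proof}

\subsection{A dual description}

We will need a flow on $\Omega$ that certifies \eqref{iso}. It matters that the flow runs only upward, which is expressed by the lower bound $\sigma_wY_w\ge0$ below.

\begin{lemma}\label{lem:flow}
Let $h=0$ and $\kappa=\kappa(J,0)$. There are functions $Y_w:\Omega\to\mathbb R$, $w\in V$, such that
\begin{equation}\label{flow}
\sum_wY_w=M,\qquad E_wY_w=0,\qquad 0\le\sigma_wY_w\le\kappa .
\end{equation}
\end{lemma}

\begin{proof}
Fix $K>\kappa$. Let $\psi(x)=\min\{x,K\}$ and $\Phi(x)=\int_0^x\psi$, so that $\Phi(x)\ge Kx-K^2/2$. Consider
\[
\Lambda(u)=\pi[uM]-\sum\nolimits^+c_w\Phi(\nabla_wu).
\]
Since $\pi[M]=0$, adding a constant to $u$ does not change $\Lambda(u)$. For increasing $u$, \eqref{iso} gives $\Lambda(u)\le C-(K-\kappa)D(u)$ with $C$ independent of $u$. As $D$ is a norm modulo constants, $\Lambda$ has a maximizer $u$ on the closed convex cone of increasing functions.

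The gradient of $\Lambda$ at $u$ in $L^2(\pi)$ is $M-\sum_wY_w$, where
\[
Y_w=\sigma_w\,\frac{c_w}{\pi}\,\psi(\nabla_wu)=\sigma_w\min\{1,e^{-2\sigma_wH_w}\}\,\psi(\nabla_wu).
\]
These functions satisfy $E_wY_w=0$ and $0\le\sigma_wY_w\le K$.

We claim that $u-Y_w/2$ is increasing. Write $u_\pm=u(\sigma^{w,\pm})$ and $r_\pm=\min\{1,e^{\mp2H_w}\}$. The values of $u-Y_w/2$ at $\sigma^{w,+}$ and $\sigma^{w,-}$ are
\[
u_+-\tfrac12r_+\psi(u_+-u_-)\qquad\text{and}\qquad u_-+\tfrac12r_-\psi(u_+-u_-).
\]
The first is at least the second, because $0\le\psi(u_+-u_-)\le u_+-u_-$. For fixed $r_\pm$, both are increasing in $(u_+,u_-)$, because $\psi$ is increasing and $1$-Lipschitz. Raising a spin other than $\sigma_w$ raises $u_+$, $u_-$ and $r_-$, and lowers $r_+$. It therefore raises both values, and the claim follows.

Averaging over $w$, we see that $u+\frac1{2n}(M-\sum_wY_w)$ lies in the cone. So we can move from $u$ in the direction of the gradient without leaving the cone, and maximality forces the gradient to vanish. This gives \eqref{flow} with $K$ in place of $\kappa$. Let $K\downarrow\kappa$ and pass to a convergent subsequence.
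\end{proof}

\section{Deleting vertices in zero field}\label{sec:delete}

This section provides the comparison on which both main theorems rest.

\begin{proposition}\label{prop:delete}
For every nonempty $W\subset V$, we have $\kappa(J|_W,0)\le\kappa(J,0)$.
\end{proposition}

We will vary one coupling $J_{ab}$ at a time, so we need to control covariances with $\sigma_a\sigma_b$.

\subsection{Two replicas}

We use Ginibre's duplication~\cite{Ginibre} together with the two-replica clusters of Chayes, Machta and Redner~\cite{CMR}; see~\cite{EHL} for related recent work. Fix $a\ne b$. Let $\sigma$, $\eta$ and $(\xi_{uv})$ be independent, where $\sigma,\eta\sim\pi_{J,0}$ and $\xi_{uv}$ is Bernoulli with parameter $1-e^{-4J_{uv}}$. Call the pair $uv$ {\em open} if
\[
\xi_{uv}=1,\qquad\sigma_u=\sigma_v,\qquad\eta_u=\eta_v .
\]
Let $\omega$ be the set of open pairs, and let $C_v$ be the open cluster of $v$.

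Put $\tau_v=\sigma_v\eta_v$. In the joint weight of $(\sigma,\eta,\omega)$, a pair with $\tau_u\ne\tau_v$ is closed and contributes a factor $1$. A pair with $\tau_u=\tau_v$ contributes $e^{-2J_{uv}}$ if it is closed and $e^{2J_{uv}}-e^{-2J_{uv}}$ if it is open. Among triples in which $\sigma$ and $\eta$ are constant on clusters, the weight thus depends only on $(\tau,\omega)$. It follows that reversing both $\sigma$ and $\eta$ on $C_a$, or on $C_b$, preserves the law of $(\sigma,\eta,\omega)$.

On the event $\tau_a\ne\tau_b$, the clusters $C_a$ and $C_b$ are disjoint. For $s,t\in\{+,-\}$, let $\zeta^{st}$ be $\sigma$ with $C_a$ set to $s$ and $C_b$ set to $t$. For a function $k$ on $\Omega$, put
\[
k^\vee=\max\{k(\zeta^{+-}),k(\zeta^{-+})\},\qquad k^\wedge=\min\{k(\zeta^{+-}),k(\zeta^{-+})\}.
\]
None of these quantities is changed by the two reversals. Define the events
\[
B_\pm=\{\sigma_a=\sigma_b=\pm1,\ \eta_a\ne\eta_b\},
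\]
so that $\sigma=\zeta^{++}$ on $B_+$ and $\sigma=\zeta^{--}$ on $B_-$. For any function $\Theta$,
\[
\Cov(\Theta,\sigma_a\sigma_b)=\E\big[\Theta(\sigma)(\sigma_a\sigma_b-\eta_a\eta_b)\big]=2\,\E\big[\Theta(\sigma)\sigma_a\sigma_b1_{\{\tau_a\ne\tau_b\}}\big].
\]
Splitting according to $(\sigma_a,\sigma_b)$ and applying the reversals, we obtain
\begin{equation}\label{square}
\Cov(\Theta,\sigma_a\sigma_b)=2\,\E\Big[1_{B_+}\big(\Theta(\zeta^{++})+\Theta(\zeta^{--})-\Theta(\zeta^{+-})-\Theta(\zeta^{-+})\big)\Big].
\end{equation}

\begin{lemma}\label{lem:psi}
Let $g$ be increasing and independent of $\sigma_w$. With $\eta$, $\xi$ and the other spins of $\sigma$ held fixed,
\[
\Psi_g=1_{B_+}\big(g(\sigma)-g^\vee\big)+1_{B_-}\big(g(\sigma)-g^\wedge\big)
\]
is an increasing function of $\sigma_w$.
\end{lemma}

\begin{proof}
The first term is nonnegative and the second is nonpositive. If $w\in\{a,b\}$, the first vanishes when $\sigma_w=-1$ and the second vanishes when $\sigma_w=+1$, which proves the claim.

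Let $w\notin\{a,b\}$, and raise $\sigma_w$. This changes neither $B_\pm$ nor $g(\sigma)$. On $B_+$, the clusters $C_a$ and $C_b$ consist of plus spins of $\sigma$, so they can only grow. The configurations $\zeta^{-+}$ and $\zeta^{+-}$ are obtained by setting one of these clusters to minus, so they can only decrease away from $w$. Hence $g^\vee$ does not increase. On $B_-$, the clusters consist of minus spins and can only shrink. Now $\zeta^{+-}$ and $\zeta^{-+}$ are obtained by setting one cluster to plus, so again they can only decrease away from $w$. Hence $g^\wedge$ does not increase.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:delete}}

The main step is a correlation inequality for an optimal set.

\begin{lemma}\label{lem:cov}
Let $h=0$ and $\kappa=\kappa(J,0)$. Let $f=1_A$, where $A$ attains the maximum in \eqref{kappadef}, and let $g_w$ be given by \eqref{gdef}. Then
\[
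\Theta=fM-\kappa\sum_w|f-g_w|
\]
satisfies $\pi[\Theta]=0$ and $\Cov(\Theta,\sigma_a\sigma_b)\ge0$ for all $a\ne b$.
\end{lemma}

\begin{proof}
The first claim is the optimality of $A$, together with $\pi[M]=0$. Take $Y_w$ from Lemma~\ref{lem:flow}. Since $\pi[Y_wg_w]=0$,
\[
0=\pi[\Theta]=\sum_w\pi\big[Y_w(f-g_w)-\kappa|f-g_w|\big].
\]
Each integrand is nonpositive, because $|Y_w|\le\kappa$. So each vanishes identically, and
\begin{equation}\label{slack}
\Theta=\sum_wY_wg_w .
\end{equation}

We now bound the two negative terms of \eqref{square} by sorting. We have $M(\zeta^{++})+M(\zeta^{--})=M(\zeta^{+-})+M(\zeta^{-+})$, and $M(\zeta^{++})$ is the largest of these four values. Therefore
\[
(fM)(\zeta^{+-})+(fM)(\zeta^{-+})\le f^\vee M(\zeta^{++})+f^\wedge M(\zeta^{--}).
\]
Matching two pairs of real numbers in order minimizes the sum of the distances, so
\[
|f-g_w|(\zeta^{+-})+|f-g_w|(\zeta^{-+})\ge|f^\vee-g_w^\vee|+|f^\wedge-g_w^\wedge| .
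\]
Substitute $M=\sum_wY_w$ and use the inequality $yx-\kappa|x-x'|\le yx'$, valid for $|y|\le\kappa$. This gives
\[
\Theta(\zeta^{+-})+\Theta(\zeta^{-+})\le\sum_w\big(Y_w(\zeta^{++})\,g_w^\vee+Y_w(\zeta^{--})\,g_w^\wedge\big).
\]
Insert this bound in \eqref{square}, and use \eqref{slack} at $\zeta^{++}$ and $\zeta^{--}$. Reversing both clusters moves the terms involving $Y_w(\zeta^{--})$ from $B_+$ to $B_-$. We arrive at
\[
\Cov(\Theta,\sigma_a\sigma_b)\ge2\sum_w\E\big[Y_w(\sigma)\Psi_{g_w}\big].
\]
In the term indexed by $w$, condition on $\eta$, $\xi$ and all spins of $\sigma$ except $\sigma_w$. Since $\sigma$ is independent of $(\eta,\xi)$, the conditional mean of $Y_w$ is $E_wY_w=0$. Moreover $Y_w$ is increasing in $\sigma_w$ by \eqref{flow}, and so is $\Psi_{g_w}$ by Lemma~\ref{lem:psi}. Two increasing functions of one variable are nonnegatively correlated, so every term is nonnegative.
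\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:delete}]
Keep the notation of Lemma~\ref{lem:cov}. Add $\delta>0$ to $J_{ab}$, and denote the new objects by $\pi^\delta$, $D^\delta$ and $\kappa^\delta$. By the lemma, as $\delta\downarrow0$,
\[
\pi^\delta[\Theta]=\delta\Cov(\Theta,\sigma_a\sigma_b)+O(\delta^2)\ge-C\delta^2 .
\]
By \eqref{Ddef}, it follows that $\pi^\delta[fM]\ge\kappa D^\delta(f)-C\delta^2$. Since $\pi^\delta[M]=0$ and $D^\delta(f)\to D(f)>0$, we get $\kappa^\delta\ge\kappa-C'\delta^2$.

Thus $\kappa(J,0)$ is a continuous function of $J_{ab}\ge0$ whose lower right derivative is everywhere nonnegative. It is therefore increasing in $J_{ab}$. Now set to zero all couplings with an endpoint outside $W$. This does not increase $\kappa$. In the resulting model, restricting \eqref{kappadef} to sets that depend only on the spins in $W$ gives exactly $\kappa(J|_W,0)$.
\end{proof}

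We record the form in which the proposition will be applied.

\begin{corollary}\label{cor:mixture}
Let $\sigma\sim\pi_{J,h}$, let $W\subset V$ be random, and let $\mathcal G$ be generated by $W$ and the spins outside $W$. Suppose that, for some fixed couplings $J'\ge0$, the conditional law of $(\sigma_v)_{v\in W}$ given $\mathcal G$ is $\pi_{J'|_W,0}$. Then for every increasing $f$,
\[
\E[f(\sigma)M_W(\sigma)]\le\kappa(J',0)\,D(f),
\]
where $D$ is computed under $\pi_{J,h}$.
\end{corollary}

\begin{proof}
Let $(g_w)$ attain the minimum in \eqref{Ddef} under $\pi_{J,h}$. Given $\mathcal G$, the function $f$ is increasing in the spins of $W$, and $M_W$ has mean zero. Apply \eqref{iso} and \eqref{Ddef} to the conditional law, and then Proposition~\ref{prop:delete}. This yields
\[
\E[fM_W\mid\mathcal G]\le\kappa(J',0)\sum_{w\in W}\E\big[|f-g_w|\,\big|\,\mathcal G\big],
\]
which also holds when $W=\emptyset$. Now take expectations.
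\end{proof}

\section{Arbitrary fields}\label{sec:any}

\subsection{Statement of the main results}

The following two theorems answer (Q2).

\begin{theorem}\label{thm:any}
For all $J\ge0$, $h\in\mathbb R^V$ and $\varepsilon\in(0,1)$,
\[
\trel(J,h)\le4n\,\trel(2J,0),\qquad\tmix(J,h;\varepsilon)\le4n\log(n/\varepsilon)\,\trel(2J,0).
\]
Moreover,
\begin{equation}\label{hereditary}
\trel(J,h)\le\max_{\emptyset\ne W\subset V}\trel(2J|_W,0).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $0<c<2$. There are a path, with unit nearest-neighbor couplings $J$, and a field $h$ such that, as $\beta\to\infty$,
\[
\frac{\trel(\beta J,\beta h)}{\trel(c\beta J,0)}\to\infty\qquad\text{and}\qquad\frac{\trel(\beta J,\beta h)}{\trel(\beta J,0)^c}\to\infty .
\]
\end{theorem}

In particular, the zero-field model is not always the slowest one at a given temperature. A field of both signs can nearly square the relaxation time.

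\subsection{Proof of Theorem~\ref{thm:any}}

We use the classical fact that the field cancels on the set where two replicas disagree~\cite{Ginibre,CMR}. For a recent use of equilibrium disagreements in low-temperature sampling, see~\cite{GS}.

\begin{proof}
Let $\sigma$ and $\eta$ be independent samples of $\pi_{J,h}$, and put $W=\{v:\sigma_v\ne\eta_v\}$. Let $\mathcal G$ be generated by $W$ and the spins outside $W$. The pair has weight
\[
\exp\Big(\sum_{\{u,v\}}J_{uv}(\sigma_u\sigma_v+\eta_u\eta_v)+\sum_vh_v(\sigma_v+\eta_v)\Big).
\]
The field terms with $v\in W$ vanish, and so do the coupling terms with exactly one endpoint in $W$. A pair inside $W$ contributes $2J_{uv}\sigma_u\sigma_v$. Hence, given $\mathcal G$, the spins of $\sigma$ in $W$ have law $\pi_{2J|_W,0}$. For increasing $f$, Corollary~\ref{cor:mixture} gives
\[
\Cov(f,M)=\E\big[f(\sigma)(M(\sigma)-M(\eta))\big]=2\,\E[f(\sigma)M_W(\sigma)]\le2\kappa(2J,0)D(f).
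\]
By Lemma~\ref{lem:kappa}, $\kappa(J,h)\le2\kappa(2J,0)\le4n\,\trel(2J,0)$. The same lemma now gives the first two claims.

For \eqref{hereditary}, let $t^*$ be its right-hand side and let $f$ be arbitrary. Given $\mathcal G$, the difference $F=f(\sigma)-f(\eta)$ is an odd function of $(\sigma_v)_{v\in W}$, so it has conditional mean zero. The function $F_w=(E_wf)(\sigma)-(E_wf)(\eta)$ does not depend on the spins at $w$. The Poincar\'e inequality for the conditional law therefore gives
\[
2\Var(f)=\E[F^2]\le t^*\sum_{w\in V}\E\big[(F-F_w)^2\big]=2t^*\mathcal E(f,f).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

In zero field, a path can be reversed by moving one domain wall across it. We choose a field that forces two walls.

\begin{proof}
Choose $\ell$ with $c<2-2/\ell$. Take $V=\{0,\dots,\ell+1\}$ and $n=\ell+2$. Put $h_0=h_{\ell+1}=4$ and $h_i=-2/\ell$ for $1\le i\le\ell$. Then $\pi_{\beta J,\beta h}\propto e^{-\beta U}$, where
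\[
U(\sigma)=2\,\#\{i:\sigma_i\ne\sigma_{i+1}\}+2\sum_{i:\sigma_i=-1}h_i .
\]
Let $N$ be the number of minus spins among $1,\dots,\ell$. If an endpoint is minus, then $U\ge4$. If both endpoints are plus and $N\ge1$, then $U\ge4-4N/\ell$. So $U\ge0$, with equality at the all-plus state and at the state with plus endpoints and $N=\ell$. It follows that $A=\{N=0\}$ and its complement both have probability at least $2^{-n}$. Each of the $4\ell$ edges of the cube that leave $A$ ends at a state with $N=1$, where $U\ge4-4/\ell$. Therefore
\begin{equation}\label{lower}
\trel(\beta J,\beta h)\ge\frac{\Var(1_A)}{\mathcal E(1_A,1_A)}\ge\frac{4^{-n}}{4\ell}\,e^{(4-4/\ell)\beta}.
\end{equation}

Next consider zero field with coupling $b$. Starting from all plus, the means $m_i(t)$ of the spins solve Glauber's linear equations $m'=Qm$; see for example~\cite{Nacu}. At interior sites, $(Qm)_i=\frac12\tanh(2b)(m_{i-1}+m_{i+1})-m_i$. At the ends, $(Qm)_0=\tanh(b)\,m_1-m_0$, and symmetrically at $n-1$. Put
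\[
z_i=ne^{2b}+i(n-1-i),\qquad z_*=\max_iz_i\le2n^2e^{2b}.
\]
Since $1-\tanh b\ge e^{-2b}$, we have $(Qz)_i\le-1\le-z_i/z_*$ for all $i$. The off-diagonal entries of $Q$ are nonnegative and $m(0)\le z$, so $m(t)\le ze^{-t/z_*}$. By spin-flip symmetry and the coupling argument of Lemma~\ref{lem:kappa},
\[
\trel(bJ,0)\le z_*\le2n^2e^{2b}.
\]
Compare this with \eqref{lower}, first for $b=c\beta$ and then for $b=\beta$.
\end{proof}

\section{Fields of one sign}\label{sec:plus}

\subsection{Statement of the main result}

When the field has one sign, the temperature need not be changed. This answers (Q1).

\begin{theorem}\label{thm:plus}
Let $J\ge0$, and suppose that $h\ge0$ or $h\le0$. Then for all $\varepsilon\in(0,1)$,
\begin{align*}
\trel(J,h)&\le4(\Delta+1)n^2\,\trel(J,0),\\
\tmix(J,h;\varepsilon)&\le4(\Delta+1)n^2\log(n/\varepsilon)\,\trel(J,0).
\end{align*}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:plus}}

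By symmetry we may take $h\ge0$. Add a ghost vertex $\gh$ with $J_{v\gh}=h_v$, and consider the graph of positive couplings on $V\cup\{\gh\}$. Each vertex of $V$ has degree at most $\Delta+1$ in this graph. We use the Edwards--Sokal coupling~\cite{ES}. Sample a set of edges $\omega$ from
\[
\phi(\omega)\propto2^{k(\omega)}\prod_{e\in\omega}(e^{2J_e}-1),
\]
where $k(\omega)$ is the number of clusters. Give spin $+1$ to the cluster of $\gh$ and independent fair signs to the other clusters. The result $\sigma$ has law $\pi_{J,h}$.

Let $W=\{v\in V:v\not\leftrightarrow\gh\}$. Given $W$, the weight of $\omega$ factorizes over $W$ and its complement. So the spins in $W$ have law $\pi_{J|_W,0}$, and the other spins are plus. Fix an increasing function $f$, and put
\[
F(\omega)=\E[f(\sigma)\mid\omega],\qquad R_u=\E\big[f(\sigma)\sigma_u1_{\{u\in W\}}\big].
\]
Since $\E[\sigma_x\mid\omega]=1_{\{x\leftrightarrow\gh\}}$,
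\begin{equation}\label{split}
\Cov(f,\sigma_x)=R_x+\Cov_\phi\big(F,1_{\{x\leftrightarrow\gh\}}\big).
\end{equation}
Corollary~\ref{cor:mixture} controls the sum of the first terms:
\begin{equation}\label{Rbound}
\sum_uR_u=\E[fM_W]\le\kappa(J,0)D(f).
\end{equation}
For the second term we use the path switching of Jerrum and Sinclair~\cite{JS}, carried over to $\phi$ by the coupling of Grimmett and Janson~\cite{GrJ}. This combination is due to Guo and Jerrum~\cite{GuJ}, and was extended to fields of one sign in~\cite{FGW}.

\begin{lemma}\label{lem:worm}
For every $x\in V$, we have $\Cov_\phi(F,1_{\{x\leftrightarrow\gh\}})\le(\Delta+1)\sum_uR_u$.
\end{lemma}

\begin{proof}
Put $\theta_e=\tanh J_e$ and $\wt(S)=\prod_{e\in S}\theta_e$. Let $\mathcal C$ be the family of edge sets with all degrees even. For $u\ne v$, let $\mathcal C_{uv}$ be the family of edge sets whose odd vertices are exactly $u$ and $v$, and put $\mathcal C_{uu}=\mathcal C$. Let $Z=\sum_{S\in\mathcal C}\wt(S)$, and let $X$ contain each edge $e$ independently with probability $\theta_e$. Then
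\begin{equation}\label{even}
\sum_{S\in\mathcal C_{uv}}\wt(S)\,\PP(S\cup X=\omega)=Z\,\phi(\omega)\,1_{\{u\leftrightarrow v\}}.
\end{equation}
Indeed, every $S\subset\omega$ contributes $\prod_{e\in\omega}\theta_e\prod_{e\notin\omega}(1-\theta_e)$. The number of such $S$ in $\mathcal C_{uv}$ is $2^{|\omega|-(n+1)+k(\omega)}$ if $u\leftrightarrow v$, and zero otherwise. Finally $2\theta_e/(1-\theta_e)=e^{2J_e}-1$, and the case $u=v$ fixes the normalization. Summing \eqref{even} over $\omega$ shows that each $\mathcal C_{uv}$ has total weight at most $Z$.

Put $\bar F(S)=\E[F(S\cup X)]$. By \eqref{even},
\begin{equation}\label{pairs}
Z^2\Cov_\phi\big(F,1_{\{x\leftrightarrow\gh\}}\big)=\sum_{S\in\mathcal C_{x\gh},\,S'\in\mathcal C}\wt(S)\wt(S')\big(\bar F(S)-\bar F(S')\big).
\end{equation}
The symmetric difference $S\triangle S'$ contains a simple path $\gamma=(v_0,\dots,v_p)$ from $x$ to $\gh$. Choose it as a function of $S\triangle S'$ alone, and let $\gamma_j$ be the set of its first $j$ edges. Replacing $(S,S')$ by $(S\triangle\gamma_j,S'\triangle\gamma_j)$ preserves both the symmetric difference and the product of the weights. For $j=p$, this is a bijection from $\mathcal C_{x\gh}\times\mathcal C$ onto $\mathcal C\times\mathcal C_{x\gh}$. We may therefore replace $\bar F(S')$ by $\bar F(S\triangle\gamma_p)$ in \eqref{pairs}, and then use
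\[
\bar F(S)-\bar F(S\triangle\gamma_p)\le\sum_{i=1}^p\big|\bar F(S\triangle\gamma_{i-1})-\bar F(S\triangle\gamma_i)\big| .
\]

Consider step $i$, with edge $e=v_{i-1}v_i$. Let $j\in\{i-1,i\}$ be the index for which $e\notin S\triangle\gamma_j$, and put
\[
v=v_j,\qquad T=S\triangle\gamma_j\in\mathcal C_{v\gh},\qquad T'=S'\triangle\gamma_j\in\mathcal C_{xv}.
\]
The $i$th term equals $|\bar F(T\cup\{e\})-\bar F(T)|$. The map $(S,S',i)\mapsto(e,v,T,T')$ is injective: $T\triangle T'$ determines $\gamma$, and then $e$ determines $i$ and $v$ determines $j$. Summing over $T'$ gives at most $Z$, and the sum over $T$ is bounded using \eqref{even}. Hence
\[
\Cov_\phi\big(F,1_{\{x\leftrightarrow\gh\}}\big)\le\sum_e\sum_{v\in e}\phi\Big[\big|F(\omega\cup\{e\})-F(\omega)\big|\,1_{\{v\leftrightarrow\gh\}}\Big].
\]

Write $e=uv$, and suppose that $v\leftrightarrow\gh$. If also $u\leftrightarrow\gh$, adding $e$ does not change the clusters. Otherwise $u\in W$, and adding $e$ fixes the sign of the cluster of $u$ to be plus. In that case
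\[
F(\omega\cup\{e\})-F(\omega)=\E[f\mid\omega,\sigma_u=1]-\E[f\mid\omega]=\E[f\sigma_u\mid\omega],
\]
which is nonnegative because $f$ is increasing. So the term indexed by $(e,v)$ is zero if $u=\gh$ and at most $R_u$ if $u\in V$. Each $u\in V$ occurs at most $\Delta+1$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plus}]
Sum \eqref{split} over $x$, and apply Lemma~\ref{lem:worm} and \eqref{Rbound}. For every increasing $f$,
\[
\Cov(f,M)\le\big(1+n(\Delta+1)\big)\,\kappa(J,0)\,D(f).
\]
By Lemma~\ref{lem:kappa}, $\kappa(J,h)\le2(\Delta+1)n\,\kappa(J,0)\le4(\Delta+1)n^2\,\trel(J,0)$. The same lemma gives both claims.
\end{proof}

\section{Conclusion}

On any sequence of graphs, polynomial relaxation in zero field implies polynomial mixing in every field of one sign at the same temperature. It also implies polynomial mixing in every field and under every boundary condition at twice the temperature. For a comparison that is linear in the zero-field relaxation time, the factor two in the temperature is optimal.

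Two questions are not settled here. The first is whether the polynomial prefactors in the relaxation-time bounds can be removed. By \eqref{hereditary}, Peres's conjecture would give $\trel(J,h)\le\trel(2J,0)$. The second is whether, for fields of both signs, $\trel(J,h)$ is bounded by a fixed power of $n\,\trel(J,0)$. Theorem~\ref{thm:sharp} shows that this power would have to be at least two.

\end{document}
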